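\documentclass{amsart}
\usepackage{amsfonts,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}

\def\G{{\mathcal G}}
\def\D{{\mathcal D}}
\def\R{{\mathcal R}}
\def\Z{{\mathbb Z}}
\def\Cone{\operatorname{Cone}}

\title{Poly-freeness for all even Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An Artin group is even if each of its defining relations has the form
$(st)^k=(ts)^k$. We prove that every even Artin group is normally
poly-free. This answers a question of Bestvina for these groups, and
implies that they satisfy the Farrell--Jones conjecture and the
Baum--Connes conjecture with coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Even Artin groups are the groups given by finite presentations in which
each pair of generators $s,t$ is subject to at most one relation, of the
form $(st)^k=(ts)^k$. The right-angled Artin groups are those in which
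$k$ is always~$1$. Geometric invariants of even Artin groups were
studied in~\cite{Koc21}, and their cohomology rings in~\cite{ELM26}.

A group $G$ is {\it poly-free} if it has a subnormal series
$G=G_0\geq G_1\geq\dots\geq G_r=1$ whose factors are free groups,
possibly of infinite rank. It is {\it normally poly-free} if the $G_i$
can be chosen normal in~$G$. Bestvina~\cite{Bes99} asked whether all
Artin groups are virtually poly-free.

Poly-freeness is known for right-angled Artin groups
(see~\cite{HS07}), for even Artin groups of FC type~\cite{BMP19}, and
for even Artin groups that are of large type or have three
generators~\cite{Bla21}. Wu~\cite{Wu22} reduced the problem for even
Artin groups to the case of a complete defining graph. As far as we
know, that case has remained open, even for the group on four
generators in which two disjoint pairs commute and the other four pairs
satisfy $(st)^2=(ts)^2$.

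Our result is the following.

\begin{theorem}\label{thm}
Let $A$ be an even Artin group with standard generating set $S$, where
$|S|=n\geq1$. Then the intersection $N(A)$ of the normal closures of the
$n$ elements of $S$ is a free group. Moreover, $A$ is normally
poly-free, with a series of length at most $2^n-1$.
\end{theorem}

The word ``even'' cannot be omitted, because the braid group on five
strands has a non-trivial perfect subgroup and so is not poly-free.
We do not address Bestvina's question for Artin groups that are not
even.

We next fix notation. For distinct $s,t\in S$ let
$m_{st}=m_{ts}\in\{2,4,6,\dots\}\cup\{\infty\}$ be the {\it label} of the
pair $\{s,t\}$, so that
$$
A=\langle S\,|\,(st)^{m_{st}/2}=(ts)^{m_{st}/2}\ \ (m_{st}<\infty)\rangle.
$$
For $T\subseteq S$ let $A_T$ be the subgroup generated by~$T$. As the
labels are even, killing the generators outside $T$ defines a retraction
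$\rho_T:A\to A_T$. It follows that $A_T$ is the Artin group on $T$ with
the same labels, that $\rho_T\rho_U=\rho_{T\cap U}$, and that
$A_T\cap A_U=A_{T\cap U}$. In this notation
$$
N(A)=\bigcap_{T\subsetneq S}\ker\rho_T,
$$
so $N(A)$ meets every conjugate of $A_T$ trivially when $T\neq S$.

A subset $T$ is {\it spherical} if the corresponding Coxeter group is
finite. Every irreducible finite Coxeter group of rank at least three has
a label~$3$. Hence, in our setting, $T$ is spherical exactly when it can
be partitioned into {\it blocks} $T_1,\dots,T_r$ such that
\begin{itemize}
\item[(i)] each block is a singleton or a pair $\{s,t\}$ with
$4\leq m_{st}<\infty$; and
\item[(ii)] $m_{st}=2$ whenever $s$ and $t$ lie in different blocks.
\end{itemize}
In that case $A_T=A_{T_1}\times\dots\times A_{T_r}$.

For $m_{st}<\infty$ let $\Lambda_{st}$ be the graph whose vertices are
the left cosets of $\langle s\rangle$ and $\langle t\rangle$ in
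$A_{\{s,t\}}$, with an edge joining $h\langle s\rangle$ to
$h\langle t\rangle$ for each $h\in A_{\{s,t\}}$. By a lemma of Appel and
Schupp~\cite[Lemma~6]{AS83}, a non-empty cyclically reduced word in $s$
and $t$ that is trivial in $A_{\{s,t\}}$ has at least $2m_{st}$
syllables. Thus $\Lambda_{st}$ has girth at least $2m_{st}$; in other
words, the Gersten--Stallings angle~\cite{Sta91} between
$\langle s\rangle$ and $\langle t\rangle$ is at most $\pi/m_{st}$.

\section{Proof of Theorem~\ref{thm}}

As in~\cite{HS07,BMP19,Bla21}, we study the kernel of the retraction that
kills one generator. This kernel need not be free. However, it resembles
a non-spherical Pride group, with ``lines'' of infinitely many generators
in place of edges. We can therefore use the method of Kopteva and
Williams~\cite{KW08} (see also~\cite{HK06}), in which a van Kampen
diagram is divided into maximal regions and its curvature is estimated
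by Gersten--Stallings angles. This gives a Freiheitssatz
(Claim~\ref{frei}), analogous to that of Corson~\cite{Cor96}, with which
we assemble the kernel by successive amalgamations. The order of
assembly comes from a ${\rm CAT}(0)$ metric, as provided by
Charney~\cite{Cha00}. Retractions were combined with Bass--Serre theory,
for the splittings that come from infinite labels, in~\cite{Wu22}.

Fix $z\in S$, let $B=A_{S\setminus\{z\}}$, and let $H$ be the kernel of
the retraction $A\to B$. Then $N(A)\leq H$. Put
$$
L=\{s\in S\setminus\{z\}\,|\,m_{sz}=2\},\qquad
M=\{s\in S\setminus\{z\}\,|\,4\leq m_{sz}<\infty\}.
$$
A {\it point} is a coset $\omega=gA_L$ with $g\in B$, and we write
$z_\omega=gzg^{-1}$. A {\it line} is a set of points of the form
$$
\ell(g,a)=\{ga^iA_L\,|\,i\in\Z\}\qquad(g\in B,\ a\in M).
$$
The exponent sum of any generator outside $L$ is well defined on points.
Hence the points $ga^iA_L$ are distinct, and the set $\ell(g,a)$
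determines both $a$ and the order of these points.

The kernel of $B*\langle z\rangle\to B$ is free on the elements
$gzg^{-1}$ ($g\in B$), and $H$ is obtained from it by imposing the
$B$-conjugates of the relations that involve~$z$. Therefore $H$ has a
presentation with one generator $z_\omega$ for each point and, for each
line $\ell(g,a)$, the relations
\begin{equation}\label{rel}
z_iz_{i+1}\dots z_{i+k-1}=z_{i+1}z_{i+2}\dots z_{i+k}\qquad(i\in\Z),
\end{equation}
where $k=m_{az}/2\geq2$ and $z_i$ is the generator of the point
$ga^iA_L$.

A {\it configuration} $Y$ is a set of points together with a set of lines
that consist of points of~$Y$. Unions and intersections of configurations
are taken separately on points and on lines. Let $H(Y)$ be the group with
a generator $z_\omega$ for each point of $Y$ and the
relations~(\ref{rel}) for each line of~$Y$. Thus $H=H(\G)$, where $\G$
consists of all points and all lines. We regard a single line $\ell$ as a
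configuration. Since $z_i$ and $z_{i+k}$ each occur once in~(\ref{rel}),
the group $H(\ell)$ is free on any $k$ consecutive generators.

For $g\in B$ and $T\subseteq S\setminus\{z\}$ let $F(gA_T)$ be the
configuration with points $hA_L$ and lines $\ell(h,a)$, where $h\in gA_T$
and $a\in T\cap M$. Since $A_T\cap A_L=A_{T\cap L}$, this is a translate
of the configuration obtained by applying the construction of $\G$ to the
Artin group $A_{T\cup\{z\}}$. Consequently
\begin{equation}\label{emb}
H(F(gA_T))\to H\ \mbox{ is injective, with image in }\
gA_{T\cup\{z\}}g^{-1}.
\end{equation}
Taking $T=\{a\}$, we see that each $H(\ell)$ embeds in~$H$. We call
$F(gA_T)$ {\it spherical} if $T$ is spherical. A configuration
$E\subseteq F$ is {\it full} in $F$ if every line of $F$ that contains
two distinct points of $E$ is a line of~$E$.

\begin{claim}\label{girth}
The point-line incidence graph of a spherical configuration has girth at
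least~$8$.
\end{claim}

\begin{proof}
It is enough to consider $F(A_T)$. First let $T$ be a single block. If
$|T|=1$ or $T\cap M=\emptyset$ then there is at most one line. So let
$T=\{a,c\}$ with $a\in M$. If $c\in L$ then the incidence graph is
$\Lambda_{ac}$, and otherwise it is a subgraph of the barycentric
subdivision of $\Lambda_{ac}$. In both cases its girth is at least
$2m_{ac}\geq8$.

In general, a point of $F(A_T)$ is a tuple of points of the
configurations $F(A_{T_i})$, and a line is obtained by letting one
coordinate run along a line while the others stay fixed. Suppose that two
or three distinct points are pairwise collinear. Any two of them differ
in exactly one coordinate, and this must be the same coordinate for every
pair. Hence a cycle of length $4$ or $6$ would give such a cycle for some
$F(A_{T_i})$.
\end{proof}

\begin{claim}\label{frei}
If $F$ is a spherical configuration and $E$ is full in $F$, then
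$H(E)\to H(F)$ is injective.
\end{claim}

\begin{proof}
For each line $\ell$ of $F$ take all non-empty cyclically reduced words
in the generators of $H(\ell)$ that are trivial in $H(\ell)$. Together
these form a set $\R$ of defining relators for $H(F)$.

Suppose that some word in the generators of $H(E)$ is trivial in $H(F)$
but not in $H(E)$. Among all van Kampen diagrams over $\R$ whose boundary
label is such a word, choose $D$ with the fewest regions. The boundary
label of some disk component of $D$ is again such a word, so we may
assume that $D$ is a disk. To each region we assign a line from which its
label comes.

In applying minimality we may use diagrams whose region labels are
arbitrary words that are trivial in the groups $H(\ell)$. Indeed, if such
a diagram has $q$ regions then its boundary label is a product of at most
$q$ conjugates of elements of $\R$, and so bounds a diagram over $\R$
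with at most $q$ regions. We obtain three properties of~$D$.

\smallskip\noindent
(a) {\it The boundary of each region is a simple closed curve.}
Otherwise, the boundary cycle of a region $\Delta$, with line $\ell$ say,
has a proper closed subpath enclosing a subdiagram $D_0$ that does not
contain~$\Delta$. The label of this subpath is non-empty and reduced, so
$D_0$ has at least one region. The label is trivial in $H(F)$, and hence
in $H(\ell)$ by~(\ref{emb}). Absorbing $D_0$ into $\Delta$ reduces the
number of regions.

\smallskip\noindent
(b) {\it The regions are maximal: two regions with a common edge have
different lines.} Otherwise we could delete that edge.

\smallskip\noindent
(c) {\it If a region has an edge on $\partial D$ then its line is not a
line of~$E$.} Otherwise, we could delete that edge and the region. The
new boundary label would be a word in the generators of $H(E)$
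representing the same element of $H(E)$.

\smallskip
Each edge of $D$ is labelled by some $z_\omega^{\pm1}$, and we call
$\omega$ the point of the edge. Assign to a corner of a region the angle
$\pi$ if its two edges have the same point, and the angle $\pi/2$
otherwise. Let $\theta(v)$ be the sum of the angles at a vertex $v$, and
let $q(\Delta)$ be the number of right angles in a region~$\Delta$.
Euler's formula gives
\begin{equation}\label{gb}
\sum_{\Delta}\Big(2\pi-q(\Delta)\frac\pi2\Big)
+\sum_{v\notin\partial D}\big(2\pi-\theta(v)\big)
+\sum_{v\in\partial D}\big(\pi-\theta(v)\big)=2\pi.
\end{equation}
We shall show that no term on the left is positive.

Let $\Delta$ be a region with line $\ell(g,a)$. Since $z$ has infinite
order, the label of $\Delta$ is not a power of one generator. Up to
cyclic permutation it is therefore $z_{i_1}^{p_1}\dots z_{i_q}^{p_q}$,
where $q=q(\Delta)\geq2$, the exponents are non-zero, and cyclically
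consecutive indices are distinct. Substituting $z_i=ga^iza^{-i}g^{-1}$ we
get
$$
z^{p_1}a^{i_2-i_1}z^{p_2}a^{i_3-i_2}\dots z^{p_q}a^{i_1-i_q}=1
$$
in $A_{\{a,z\}}$. The Appel--Schupp lemma yields $2q\geq2m_{az}\geq8$, so
$q(\Delta)\geq4$.

Let $v$ be an interior vertex. It has at least two corners, because the
relators are cyclically reduced. The point of the edges cannot change
exactly once as we go round $v$, so the number of right angles at $v$ is
not~$1$. Hence $\theta(v)\geq2\pi$ if some corner at $v$ has angle~$\pi$.
Suppose instead that all $\delta$ corners at $v$ are right angles. By (a)
and (b), the points of the edges and the lines of the regions around $v$
form a closed path of length $2\delta$, without backtracking, in the
incidence graph of~$F$. Then $\delta\geq4$ by Claim~\ref{girth}, and
again $\theta(v)\geq2\pi$.

Finally, let $v\in\partial D$. If $v$ has two or more corners then
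$\theta(v)\geq\pi$. If it has only one, then both edges of that corner
lie on $\partial D$, so their points belong to~$E$. These points lie on a
line which, by (c), is not a line of~$E$. As $E$ is full they coincide,
and $\theta(v)=\pi$. This contradicts~(\ref{gb}).
\end{proof}

To decide in what order to attach the spherical configurations, we use
the Deligne complex $\D$ of~$B$. We recall the facts that we need
from~\cite{CD95} (in particular, from Section~4.4 of that paper).

The complex $\D$ is the geometric realization of the poset of cosets
$gA_T$, where $g\in B$ and $T\subseteq S\setminus\{z\}$ is spherical
(possibly empty). Let $Q$ be the finite subcomplex spanned by the
vertices $A_T$, and let $Q_s\subseteq Q$ be spanned by those with
$s\in T$. The translates $gQ$ are the {\it chambers} and the translates
$gQ_s$ are the {\it mirrors}. We give $\D$ the Moussong metric, which is
$B$-invariant and piecewise Euclidean with finitely many shapes of
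simplices. Charney~\cite{Cha00} proved that this metric is
${\rm CAT}(0)$ whenever all irreducible spherical subsets have at most
two elements, as is the case here.

The local structure is as follows. Let $x\in Q$, and let
$T=\{s\,|\,x\in Q_s\}$, which is spherical, with blocks
$T_1,\dots,T_r$. The chambers containing $x$ are the $hQ$ with
$h\in A_T$. If $T_i=\{s\}$, let $\Lambda_i$ be the discrete set
$\langle s\rangle$, with distinct elements at distance $\pi$, and let
$\sigma_i=\{1\}$. If $T_i=\{s,t\}$, let $\Lambda_i$ be $\Lambda_{st}$
with edges of length $\pi/m_{st}$, and let $\sigma_i$ be the edge joining
$\langle s\rangle$ to $\langle t\rangle$. Then a small ball about $x$ is
isometric to a ball about the origin in a product of Euclidean cones
\begin{equation}\label{cone}
C\times\Cone(\Lambda_1)\times\dots\times\Cone(\Lambda_r),
\end{equation}
where $C$ is the tangent cone at $x$ of $Q\cap\bigcap_{s\in T}Q_s$. For
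$h=h_1\dots h_r$ with $h_i\in A_{T_i}$, the chamber $hQ$ corresponds to
$C\times\prod_i\Cone(h_i\sigma_i)$. For $a\in T_i$, the mirror $hQ_a$ is
the part of this chamber where the coordinate in $\Cone(\Lambda_i)$ is
the apex (if $|T_i|=1$) or lies on the ray through the vertex
$h_i\langle a\rangle$ (if $|T_i|=2$).

When $\Lambda_i$ is a graph, all its cycles have length at least $2\pi$.
So if two points of a subtree of diameter at most $\pi$ are at distance
less than $\pi$ in $\Lambda_i$, then the geodesic between them lies in
the subtree. It follows that the cone over such a subtree is convex in
$\Cone(\Lambda_i)$. When $\Lambda_i$ is discrete, the cone over any
subset is convex.

\begin{claim}\label{order}
There is a well-ordered family $(F_\alpha)$ of spherical configurations
with union $\G$ such that, writing
$Y_\alpha=\bigcup_{\beta<\alpha}F_\beta$, each $F_\alpha\cap Y_\alpha$ is
full in~$F_\alpha$.
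\end{claim}

\begin{proof}
For a point $\omega$ of $\G$ let $\D_\omega$ be the union of the chambers
$hQ$ with $h\in\omega$. We first check that $\D_\omega$ is convex. It is
a connected subcomplex, since $hQ$ and $hsQ$ share a mirror for each
$s\in L$. Let $x\in\D_\omega$. After a translation we may assume that
$\omega=A_L$ and $x\in Q$. In the notation above, the chambers of
$\D_\omega$ that contain $x$ are indexed by
$A_L\cap A_T=\prod_iA_{L\cap T_i}$. Thus, in~(\ref{cone}), $\D_\omega$
corresponds to
\begin{equation}\label{local}
C\times\Cone(X_1)\times\dots\times\Cone(X_r),
\qquad X_i=A_{L\cap T_i}\sigma_i.
\end{equation}
Each $X_i$ is a single element, an edge, the star of a vertex, or the
whole of $\Lambda_i$, so~(\ref{local}) is convex. A connected, locally
convex subcomplex of $\D$ is convex by~\cite[II.4.14]{BH99}.

Fix a vertex $o$ of~$\D$. In each chamber and in each mirror choose an
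element nearest to $o$, and let $P\subset\D$ be the set of elements
chosen. The distances $d(o,x)$, $x\in P$, take only finitely many values
in any bounded interval. This is the usual finiteness argument for
complexes with finitely many shapes: a geodesic of bounded length from
$o$ to a simplex lies in a union of boundedly many
simplices~\cite[I.7.28]{BH99}, and there are only finitely many isometry
types of such unions with a marked vertex and a marked simplex. We can
therefore well-order $P=\{x_\alpha\}$ in such a way that $d(o,x_\alpha)$
is non-decreasing.

The chambers containing $x_\alpha$ are indexed by a coset $gA_T$ with $T$
spherical; put $F_\alpha=F(gA_T)$. If $x_\alpha\in hQ$ then $hA_L$ is a
point of $F_\alpha$, and if $x_\alpha\in hQ_a$ with $a\in M$ then
$\ell(h,a)$ is a line of~$F_\alpha$. Hence the union of the $F_\alpha$
is~$\G$.

Now write $x=x_\alpha$, and let $\ell$ be a line of $F_\alpha$ containing
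distinct points $\omega,\omega'$ of~$Y_\alpha$. Translating everything,
including $o$ and $P$, we may assume that $x\in Q$, that
$F_\alpha=F(A_T)$, and that
$$
\ell=\ell(1,a),\qquad\omega=A_L,\qquad\omega'=a^eA_L,
$$
where $a\in T_1\cap M$ and $e\neq0$.

The convex set $\D_\omega$ contains $x$, and also contains some
$x_\beta$ with $\beta<\alpha$. Since $x_\beta\neq x$ and
$d(o,x_\beta)\leq d(o,x)$, the ${\rm CAT}(0)$ inequality shows that the
interior of the segment $[x,x_\beta]$ is strictly closer to $o$ than $x$
is. So there is $p\in\D_\omega$, as near to $x$ as we like, with
$d(o,p)<d(o,x)$. Choose $p'\in\D_{\omega'}$ in the same way. The segment
$[p,p']$ then lies in the ball described by~(\ref{cone}), and all of it
is strictly closer to $o$ than $x$ is.

In that ball $\D_\omega$ is given by~(\ref{local}), and $\D_{\omega'}$ is
given by~(\ref{local}) with $X_1$ replaced by $a^eX_1$. If $T_1=\{a\}$
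then $X_1$ and $a^eX_1$ are distinct singletons. If $T_1=\{a,c\}$ then,
as $a\notin L$, the set $X_1$ is either $\sigma_1$ or the star of
$\langle c\rangle$. In this case $X_1$ and $a^eX_1$ meet only in the
vertex $\langle a\rangle$, and their union is a tree of diameter at most
$4\pi/m_{ac}\leq\pi$. In either case $\Cone(X_1\cup a^eX_1)$ is convex.

It follows that at some $y\in[p,p']$ the coordinate in
$\Cone(\Lambda_1)$ lies in both $\Cone(X_1)$ and $\Cone(a^eX_1)$. This
coordinate is then the apex, or lies on the ray through
$\langle a\rangle$. For $i\geq2$ the coordinate of $y$ in
$\Cone(\Lambda_i)$ lies in the convex set $\Cone(X_i)$. Therefore
$y\in hQ_a$ for some $h\in\prod_{i\geq2}A_{L\cap T_i}$. This element $h$
belongs to $A_L$ and commutes with $a$, so $\ell(h,a)=\ell$.

Let $x_\gamma$ be the element of $P$ chosen in $hQ_a$. Then
$d(o,x_\gamma)\leq d(o,y)<d(o,x)$, so $\gamma<\alpha$. Hence $\ell$,
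being a line of $F_\gamma$, is a line of~$Y_\alpha$.
\end{proof}

Write $N=N(A)$, and suppose that $z$ can be chosen so that
$S\setminus\{z\}$ is not spherical. Take the family given by
Claim~\ref{order}, and put $E_\alpha=F_\alpha\cap Y_\alpha$. By
Claim~\ref{frei} and~(\ref{emb}), the composite
$H(E_\alpha)\to H(F_\alpha)\to H$ is injective. It also factors through
$H(Y_\alpha)$, so $H(E_\alpha)$ embeds in $H(Y_\alpha)$ too. Comparing
presentations, we obtain an amalgamated free product
\begin{equation}\label{amalgam}
H(Y_{\alpha+1})=H(Y_\alpha)*_{H(E_\alpha)}H(F_\alpha).
\end{equation}
At a limit ordinal, $H(Y_\alpha)$ is the direct limit of the preceding
groups. Hence the $H(Y_\alpha)$ form an ascending chain of subgroups of
$H$, with union~$H$.

Put $N_\alpha=N\cap H(Y_\alpha)$. If $T\subseteq S\setminus\{z\}$ is
spherical then $T\cup\{z\}\neq S$. So, by~(\ref{emb}), $N$ meets every
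conjugate of $H(F_\alpha)$ trivially. Thus $N_{\alpha+1}$ acts on the
Bass--Serre tree of~(\ref{amalgam}) with trivial edge stabilizers, and
each vertex stabilizer is trivial or conjugate in $H$ to $N_\alpha$.
By~\cite[I.5.4]{Ser80}, $N_{\alpha+1}$ is the free product of $N_\alpha$,
some further conjugates of $N_\alpha$, and a free group. Consequently, if
$N_\alpha$ is free then any basis of it extends to a basis of
$N_{\alpha+1}$. Starting from $N_0=1$ and taking unions at limit
ordinals, we obtain a free basis of~$N$.

\bigskip

There remains the case where every proper subset of $S$ is spherical. If
$|S|\leq2$ then $\G$ has at most one line, so $H$, and with it $N$, is
free. Let $|S|\geq3$, so that all labels are finite. If $S$ is spherical
then $A=A_U\times A_V$ for proper subsets $U,V$, and
$N\leq\ker\rho_U\cap\ker\rho_V=1$. If not, there are distinct
$z,s,t\in S$ with $m_{sz}\geq4$ and $m_{st}\geq4$. The set $\{z,s,t\}$ is
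not spherical, so it equals~$S$. These groups are poly-free
by~\cite{Bla21}; we give a direct proof of the precise statement that we
need.

\begin{claim}\label{three}
If $S=\{z,s,t\}$, all labels are finite, and $m_{sz},m_{st}\geq4$, then
$H$ is free.
\end{claim}

\begin{proof}
We shall well-order the lines so that each meets the union of the earlier
ones in a subset of two consecutive points. This suffices: every point
lies on a line, and two consecutive generators of $H(\ell)$ form part of
a basis, so adjoining a line amounts to taking a free product with a free
group.

Let $m_{st}=2j$ and $w=st$. Then $B=\langle s,w\,|\,sw^j=w^js\rangle$ is
an HNN extension of $\langle w\rangle$ over the central subgroup
$Z=\langle w^j\rangle$. For $h\in B$ let $\varepsilon(h)$ be the edge of
its Bass--Serre tree that joins $h\langle w\rangle$ to
$hs^{-1}\langle w\rangle=ht\langle w\rangle$. We have
$\varepsilon(h)=\varepsilon(h')$ if and only if $h'\in hZ$.

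Let $\lambda$ be a coset of $\langle s\rangle$ or $\langle t\rangle$. The
edges $\varepsilon(h)$, $h\in\lambda$, taken in order, form a path along
which the homomorphism $s\mapsto1$, $w\mapsto0$ is strictly monotone.
This path is therefore a geodesic, which we call the {\it axis}
of~$\lambda$. As $j\geq2$, neither $st$ nor $ts$ lies in $Z$. Hence
$\varepsilon(hs)\neq\varepsilon(ht^{-1})$ and
$\varepsilon(hs^{-1})\neq\varepsilon(ht)$, so the axes of
$h\langle s\rangle$ and $h\langle t\rangle$ share only the edge
$\varepsilon(h)$.

Fix a vertex $v_0$ of the tree. Let $v(\lambda)$ be the vertex of the
axis of $\lambda$ nearest to $v_0$, and let $d(\lambda)$ be its distance
from~$v_0$. Call $h\in\lambda$ {\it basic for $\lambda$} if
$\varepsilon(h)$ is incident to $v(\lambda)$. There are two such
elements, and they are consecutive.

Suppose that $h\in\lambda$ is not basic for $\lambda$, and let $\mu$ be
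the other coset through~$h$. Let $v$ be the endpoint of $\varepsilon(h)$
nearer to~$v_0$. The first edge of the geodesic from $v$ to $v_0$ lies on
the axis of $\lambda$, and so does not lie on the axis of~$\mu$. Hence
$v=v(\mu)$, and we have shown that
\begin{equation}\label{basic}
h\mbox{ is not basic for }\lambda\quad\Longrightarrow\quad
h\mbox{ is basic for }\mu\mbox{ and }d(\mu)>d(\lambda).
\end{equation}
Well-order the cosets so that $d$ is non-decreasing.

If $m_{tz}\geq4$ then the points are the elements of $B$ and the lines
are the cosets of $\langle s\rangle$ and $\langle t\rangle$.
By~(\ref{basic}), a line can meet earlier lines only in its two basic
elements.

If $m_{tz}=2$ then the points are the cosets of $\langle t\rangle$, and
each coset $\lambda$ of $\langle s\rangle$ gives the line with points
$h\langle t\rangle$, $h\in\lambda$. Let $h\in\lambda$ be non-basic, and
suppose that $\mu=h\langle t\rangle$ meets a coset $\lambda'$ of
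$\langle s\rangle$ with $d(\lambda')\leq d(\lambda)$, in the element $h'$
say. By~(\ref{basic}) we have $d(\lambda')\leq d(\lambda)<d(\mu)$, and
both $h$ and $h'$ are basic for~$\mu$. So the axes of $\lambda$ and
$\lambda'$ both pass through $v(\mu)$, and both contain the first edge of
the geodesic from $v(\mu)$ to~$v_0$. Thus $\lambda'$ is a translate of
$\lambda$ by an element of $Z$, and has the same axis. This axis shares
just one edge with that of $\mu$, so $\varepsilon(h)=\varepsilon(h')$.
Since $h,h'\in\mu$, we get $h=h'$ and $\lambda=\lambda'$. Hence, once
more, a line can meet earlier lines only in the two points given by its
basic elements.
\end{proof}

We have now proved that $N(A)$ is free for every even Artin group~$A$. To
obtain the series, list the non-empty subsets $U_1,\dots,U_r$ of $S$ in
order of non-decreasing size, where $r=2^n-1$, and put
$$
G_0=A,\qquad G_i=\ker\rho_{U_1}\cap\dots\cap\ker\rho_{U_i}.
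$$
Each $G_i$ is normal in $A$, and $G_r=1$. Every non-empty proper subset
of $U_i$ occurs earlier in the list, so
$$
G_{i-1}/G_i\cong\rho_{U_i}(G_{i-1})\leq N(A_{U_i}).
$$
The factors are therefore free, which completes the proof of
Theorem~\ref{thm}.

\section{Application}

Several properties of free groups pass along series such as the one just
constructed. Br\"uck, Kielak and Wu~\cite{BKW21} proved that every
normally poly-free group satisfies the $K$- and $L$-theoretic
Farrell--Jones conjectures with coefficients in additive categories. They
deduced these conjectures for even Artin groups of FC type, and further
families of even Artin groups were treated in~\cite{Wu22}.

Countable free groups satisfy the Baum--Connes conjecture with
coefficients~\cite{HKa01}. This conjecture holds for an extension of
countable groups if it holds for the kernel and the quotient and the
quotient is torsion-free~\cite{Oyo01}. Countable free groups also have
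asymptotic dimension at most one, and asymptotic dimension is subadditive
in extensions of countable groups~\cite{DS06}. Finally, a non-trivial
subgroup of a poly-free group maps onto a non-trivial free group, and so
onto~$\Z$. Combining these facts with Theorem~\ref{thm} gives the
following.

\bigskip\noindent
{\bf Corollary.}
{\it Every even Artin group satisfies the $K$- and $L$-theoretic
Farrell--Jones conjectures with coefficients in additive categories and
the Baum--Connes conjecture with coefficients. It has finite asymptotic
dimension and is locally indicable.}

\begin{thebibliography}{99}

\bibitem{AS83} K.~I. Appel and P.~E. Schupp, Artin groups and infinite
Coxeter groups, {\it Invent. Math.} 72 (1983).

\bibitem{Bes99} M. Bestvina, Non-positively curved aspects of Artin
groups of finite type, {\it Geom. Topol.} 3 (1999).

\bibitem{Bla21} R. Blasco-Garc\'{\i}a, Poly-freeness in large even Artin
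groups, {\it J. Group Theory} 24 (2021).

\bibitem{BMP19} R. Blasco-Garc\'{\i}a, C. Mart\'{\i}nez-P\'erez and
L. Paris, Poly-freeness of even Artin groups of FC type,
{\it Groups Geom. Dyn.} 13 (2019).

\bibitem{BH99} M.~R. Bridson and A. Haefliger, {\it Metric spaces of
non-positive curvature}, Springer, 1999.

\bibitem{BKW21} B. Br\"uck, D. Kielak and X. Wu, The Farrell--Jones
conjecture for normally poly-free groups, {\it Proc. Amer. Math. Soc.}
149 (2021).

\bibitem{Cha00} R. Charney, The Tits conjecture for locally reducible
Artin groups, {\it Internat. J. Algebra Comput.} 10 (2000).

\bibitem{CD95} R. Charney and M.~W. Davis, The $K(\pi,1)$-problem for
hyperplane complements associated to infinite reflection groups,
{\it J. Amer. Math. Soc.} 8 (1995).

\bibitem{Cor96} J.~M. Corson, Amalgamated sums of groups,
{\it Proc. Edinburgh Math. Soc.} 39 (1996).

\bibitem{DS06} A. Dranishnikov and J. Smith, Asymptotic dimension of
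discrete groups, {\it Fund. Math.} 189 (2006).

\bibitem{ELM26} M. Escart\'{\i}n Ferrer, G. Leoni and
C. Mart\'{\i}nez P\'erez, Cohomology rings and $p$-local behavior of even
Artin groups, arXiv:2606.30558.

\bibitem{HS07} S. Hermiller and Z. \v{S}uni\'c, Poly-free constructions
for right-angled Artin groups, {\it J. Group Theory} 10 (2007).

\bibitem{HKa01} N. Higson and G. Kasparov, $E$-theory and $KK$-theory for
groups which act properly and isometrically on Hilbert space,
{\it Invent. Math.} 144 (2001).

\bibitem{HK06} J. Howie and N. Kopteva, The Tits alternative for
generalized tetrahedron groups, {\it J. Group Theory} 9 (2006).

\bibitem{Koc21} D.~H. Kochloukova, On the Bieri--Neumann--Strebel--Renz
$\Sigma^1$-invariant of even Artin groups, {\it Pacific J. Math.} 312
(2021).

\bibitem{KW08} N. Kopteva and G. Williams, The Tits alternative for
non-spherical Pride groups, {\it Bull. London Math. Soc.} 40 (2008).

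\bibitem{Oyo01} H. Oyono-Oyono, Baum--Connes conjecture and extensions,
{\it J. Reine Angew. Math.} 532 (2001).

\bibitem{Ser80} J.-P. Serre, {\it Trees}, Springer, 1980.

\bibitem{Sta91} J.~R. Stallings, Non-positively curved triangles of
groups, in {\it Group theory from a geometrical viewpoint}, World
Scientific, 1991.

\bibitem{Wu22} X. Wu, Poly-freeness of Artin groups and the
Farrell--Jones conjecture, {\it J. Group Theory} 25 (2022).

\end{thebibliography}

\end{document}
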